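\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}
\def\L{\mathcal L}\def\P{\mathcal P}\def\Q{\mathcal Q}\def\K{\mathcal K}\def\cE{\mathcal E}
\def\1{\mathbf 1}\def\eps{\varepsilon}
\def\rot{\operatorname{curl}}\def\div{\operatorname{div}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\sx{\mathsf x}\def\sz{\mathsf z}\def\sa{\mathsf a}
\def\le{\leqslant}\def\ge{\geqslant}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rayleigh's law and radiative transfer]{Long-time homogenization of the Maxwell system\\ in a random dielectric:\\ Rayleigh's law and radiative transfer}
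\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $\R^3$, we consider the nonstationary Maxwell system with constant magnetic permeability and dielectric permittivity $\eta(x/\eps)$. Here $\eta$ is a bounded, uniformly positive, isotropic random field generated by a Poisson process. Neither the contrast nor the density of the inhomogeneities is assumed to be small. It is known that, for bounded times, the solutions converge to those of the homogenized system as $\eps\to0$. We find the time scale on which homogenization fails and describe the solutions on this scale. For $t=o(\eps^{-3})$, the magnetic field is close in $L_2$ to a deterministic dispersive wave. For $t=\tau\eps^{-3}$, the mean field is damped at a rate proportional to the fourth power of the frequency (Rayleigh's law), and the coefficient is expressed in terms of the electrostatic correctors. The distribution of the energy in position, wave vector, and polarization converges in probability to the solution of a radiative transfer equation.
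\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Operator error estimates for the Maxwell system}
Consider a medium with magnetic permeability $1$ and dielectric permittivity $\eta^\eps(x)=\eta(x/\eps)$. The magnetic field in it is governed by the operator
\begin{equation}\label{L}
\L_\eps=\rot(\eta^\eps)^{-1}\rot-\nabla\div .
\end{equation}
For periodic $\eta$, Birman and Suslina \cite{BSu} proved that the resolvent of $\L_\eps$ differs from the effective resolvent by $O(\eps)$ in the operator norm. Suslina \cite{Su1} obtained the same order in a bounded domain with perfectly conducting boundary, and treated variable permeability in \cite{Su2}. The nonstationary system was studied by Dorodnyi and Suslina \cite{DSu}.

In the nonstationary problem, the error bounds grow with time. This raises a basic question. \emph{For how long can a composite be replaced by a homogeneous medium, and what happens afterwards?} In a periodic medium, long waves are Bloch waves; they undergo dispersion, but are never scattered. For a disordered medium, physics predicts a different answer. By Rayleigh's law \cite{Ra}, a wave loses energy by scattering at a rate proportional to the fourth power of its frequency. In our units, this happens at times of order $\eps^{-3}$. The scattered energy should then obey the radiative transfer equation \cite{Ch,RPK}.

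\subsection{Earlier results for random media}
Qualitative homogenization in random media is classical \cite{ZhKO}; for the quantitative elliptic theory, see \cite{AKM}. An annealed resolvent estimate for the random Maxwell system is given in \cite{DGJ}. Long-time homogenization of random wave equations was developed by Benoit and Gloria \cite{BG} and by Duerinckx, Gloria, and Ruf \cite{DGR}. Their expansions are limited by the growth of the higher correctors. In dimension three, they reach times of order at most $\eps^{-3/2}$.

Transport equations have been derived rigorously under the assumption of \emph{weak} disorder. For the Schr\"odinger equation this is due to Spohn \cite{Sp} and to Erd\H os and Yau \cite{EY}, for a harmonic lattice to Lukkarinen and Spohn \cite{LS}, and for the scalar wave equation to Butz \cite{Bu}. Black, Drogin, and Hern\'andez \cite{BDH} found a resolvent approach to the weakly disordered Anderson model, which reaches beyond the kinetic time scale. For the Maxwell system, the derivation in \cite{RPK} is formal and also assumes weak disorder.

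\subsection{Main results}
We prove both predictions for the Maxwell system with disorder of \emph{arbitrary fixed strength}. A typical example is a union of randomly placed dielectric balls of any contrast and any density. Let $U_\eps(t)=\exp(-it\L_\eps^{1/2})$. Theorem~\ref{th1} states that, on divergence-free fields,
$$
\E\,U_\eps(\tau\eps^{-3})\approx
\exp\bigl(-i\tau\eps^{-3}\omega_\eps(D)-\tfrac12\tau\Gamma(D)\bigr),
\qquad \Gamma(k)=\frac{q\,c^5}{6\pi}|k|^4 .
$$
Here $\omega_\eps$ is a real effective dispersion law, $c$ is the effective speed of light, and the constant $q$ is determined by the electrostatic correctors. It follows that the solution is close to a deterministic wave for $t=o(\eps^{-3})$, and that this range is sharp if $q>0$. Theorem~\ref{th2} gives the radiative transfer equation, with polarization, for every fixed $\tau$. To our knowledge, these statements are new for disorder of fixed strength, and the Maxwell system has not been treated rigorously on this time scale before.

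The results concern isotropic Poisson media filling the whole space. We do not obtain a rate of convergence.

\subsection{The method}
We add a low-frequency potential $S^2$ to $\L_\eps$ and consider the operator $X=S(\L_\eps+S^2-z)^{-1}S$. It is quasi-local, and the resolvent of $\L_\eps$ is recovered from $(I-X)^{-1}$. All the strong local field effects are contained in $X$. By the large-scale Lipschitz estimate, one Poisson point changes $X$ only by $O(\eps^3)$. In this way the problem becomes one of weak disorder, although $X$ depends on the medium nonlinearly. The covariance identity for Poisson functionals then gives closed equations for the mean of one resolvent and for the mean of a product of two.

Several ideas are borrowed. The combination of self-consistent equations, concentration, and $L_p$-bounds of Tomas--Stein type comes from \cite{BDH}. The induction on $\Im z$ is the usual one in random matrix theory \cite{BK}. The tensor $\Q$ below is the Poisson version of the tensor describing fluctuations in elliptic homogenization \cite{GM,DGO}.

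\subsection{The plan of the paper}
The results are formulated in Section~\ref{S1}. In Section~\ref{S2}, the operator $X$ is studied. Section~\ref{S3} contains a priori estimates for the resolvent. Theorems~\ref{th1} and~\ref{th2} are proved in Sections~\ref{S4} and~\ref{S5}.

\subsection{Notation}
We put $D=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. By $B_r$ we denote the ball of radius $r$ centered at $0$, and by $\|\cdot\|_p$ the norm in $L_p(\R^3)$. The Fourier transformation is unitary. For a random variable $F$, we write $\mathring F=F-\E F$ and $\|F\|_{(p)}=(\E|F|^p)^{1/p}$. An operator and its kernel are denoted by the same letter. For $k\ne0$, let $n=k/|k|$, let $P_n$ be the projection onto $n^\perp$, and let $V_np=i\,n\times p$. Then $V_n^*=V_n$ and $V_n^2=P_n$. The measure $dn$ on the unit sphere has total mass $1$. Constants $C$ do not depend on $\eps$, which is always assumed to be small.

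\section{Statement of the problem. Main results}\label{S1}

\subsection{The medium and the model operator}
Let $\Pi$ be a Poisson process in $\R^3$ with intensity $\varrho>0$.

\begin{condition}\label{cond}
We have $\eta(x)=\eta_*\bigl((\Pi-x)\cap B_1\bigr)$, where $\eta_*$ is a measurable $O(3)$-invariant function of a finite configuration, and $\Lambda^{-1}\le\eta_*\le\Lambda$.
\end{condition}

In the \emph{model of balls}, $\eta=\eta_1$ on the union of the unit balls centered at the points of $\Pi$, and $\eta=\eta_2\neq\eta_1$ elsewhere.

The operator \eqref{L} in $L_2(\R^3;\C^3)$ is defined by its quadratic form on $H^1$. It is reduced by the subspace $J$ of divergence-free fields and equals $-\Delta$ on $J^\perp$. For $f\in J$, the fields
$$
H=U_\eps(t)f,\qquad E=i(\eta^\eps)^{-1}\rot\L_\eps^{-1/2}H
$$
solve the Maxwell system
$$
\eta^\eps\partial_tE=\rot H,\qquad \partial_tH=-\rot E,\qquad \div\eta^\eps E=\div H=0 .
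$$
Their electric and magnetic energies are equal. If $f$ is real, then the real parts form the solution with $H(0)=f$, $E(0)=0$. We always take $f$ to be deterministic.

\subsection{The effective permittivity}
We use two known facts. The first is the existence of correctors \cite[Chapter~7]{ZhKO}. There is a stationary square integrable real matrix field $\Phi$ such that, columnwise,
$$
\rot\Phi=0,\qquad \div\eta\Phi=0,\qquad \E\Phi=\1 .
$$
By isotropy, $\E\,\eta\Phi=\eta^0\1$ with a number $\eta^0\in[\Lambda^{-1},\Lambda]$. We put $c=(\eta^0)^{-1/2}$. Almost surely, $\Phi^\eps\to\1$ and $\eta^\eps\Phi^\eps\to\eta^0\1$ weakly in $L_{2,\mathrm{loc}}$.

The second is the large-scale Lipschitz estimate of Armstrong and Smart for media with finite range of dependence; see \cite{AS} and \cite[Theorem~3.3]{AKM}.

\begin{proposition}\label{Lip}
There is a random variable $r_*\ge1$, all of whose moments are finite, with the following property. If $\div\eta\nabla v=0$ in $B_R$ and $r_*\le r\le R$, then
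$$
r^{-3}\int_{B_r}|\nabla v|^2\le CR^{-3}\int_{B_R}|\nabla v|^2 .
$$
\end{proposition}

\subsection{The scattering tensor}
Let $\eta^+$ correspond to the configuration $\Pi\cup\{0\}$. Let $\Psi\in L_2(\R^3)$ be the unique curl-free matrix field such that $\Phi^+=\Phi+\Psi$ satisfies $\div\eta^+\Phi^+=0$. The \emph{polarizability} of the added point is the matrix
$$
\Theta=\int_{B_1}(\eta^+-\eta)\,\Phi^t\Phi^+\,dx .
$$
Testing the equation for $\Psi$ with $\Psi$, we get
\begin{equation}\label{Theta}
\Theta=\int(\eta^+-\eta)\Phi^t\Phi-\int\eta^+\Psi^t\Psi
=\int(\eta^+-\eta)(\Phi^+)^t\Phi^++\int\eta\,\Psi^t\Psi .
\end{equation}
So $\Theta$ is real and symmetric. By Proposition~\ref{Lip} and the ergodic theorem, $|\Theta|\le Cr_*^3$. By $\Theta(y)$ and $r_*(y)$ we denote the same variables for the configuration $\Pi-y$.

Keep each point of $\Pi$ with probability $t$ and add an independent Poisson process of intensity $(1-t)\varrho$. Let $\Pi_t$ be the result. We put
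$$
\P F=\int_0^1\E\bigl(F(\Pi_t)\mid\Pi\bigr)\,dt .
$$
The operator $\P$ preserves positivity, is a contraction in every $L_p$, and commutes with motions. On the $j$th Poisson chaos it equals $(j+1)^{-1}$; see \cite[Chapter~20]{LP}. For a $(3\times3)$-matrix $M$, define
$$
\Q[M]=\varrho\,\E\bigl[(\P\Theta)M\Theta\bigr].
$$
By isotropy, $\Q[\1]=q\1$. Here $q>0$ unless $\Theta=0$ almost surely. Finally, we put
\begin{equation}\label{GK}
\Gamma(k)=\frac{q\,c^5|k|^4}{6\pi},\qquad
(\K a)(k)=\frac{c^5|k|^4}{4\pi}\,V_n\,\Q\Bigl[\int V_{n'}\,a(|k|n')\,V_{n'}\,dn'\Bigr]V_n .
\end{equation}

\begin{remark}
In the model of balls, $q>0$. Indeed, $\eta^+-\eta$ has constant sign. So, by one of the two formulas \eqref{Theta}, $\Theta=0$ implies $\Psi=0$ and $(\eta^+-\eta)\Phi=0$. If this held almost surely, $\Phi$ would vanish outside the balls. Then $\div\Phi=0$, whence $\Phi=\1$, a contradiction.

For comparison, an isolated unit ball has $\Theta=4\pi\eta_2\theta\1$, where $\theta=(\eta_1-\eta_2)/(\eta_1+2\eta_2)$. Substituting this value and $\eta^0=\eta_2$ in \eqref{GK} gives Rayleigh's classical extinction coefficient $\Gamma/c=\frac{8\pi}3\varrho\,\theta^2|k|^4$.
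\end{remark}

\subsection{Main results}

\begin{theorem}[Rayleigh's law]\label{th1}
Suppose that Condition~\ref{cond} is satisfied. There is a real function $\Omega$ on $[0,\infty)$, with $\Omega(r)=cr+o(r)$ as $r\to0$, such that the following holds. Put $\omega_\eps(k)=\eps^{-1}\Omega(\eps|k|)$. Then for every $\tau_0<\infty$
$$
\lim_{\eps\to0}\ \sup_{0\le\tau\le\tau_0}
\Bigl\|\E\,U_\eps(\tau\eps^{-3})-e^{-i\tau\eps^{-3}\omega_\eps(D)-\tau\Gamma(D)/2}\Bigr\|_{J\cap H^1\to L_2}=0 .
$$
\end{theorem}

Since $U_\eps(t)$ is unitary, expanding the squares gives the following statement.

\begin{corollary}
Let $f\in J$ and $t=\tau\eps^{-3}$. Uniformly for bounded $\tau\ge0$,
\begin{align*}
\E\bigl\|U_\eps(t)f-e^{-it\omega_\eps(D)}f\bigr\|_2^2&\to2\int\bigl(1-e^{-\tau\Gamma/2}\bigr)|\hat f|^2\,dk,\\
\E\bigl\|U_\eps(t)f-\E\,U_\eps(t)f\bigr\|_2^2&\to\int\bigl(1-e^{-\tau\Gamma}\bigr)|\hat f|^2\,dk .
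\end{align*}
Thus, the effective dispersive wave approximates the solution whenever $t=o(\eps^{-3})$. If $q>0$, $\tau>0$, and $f\neq0$, then no deterministic field approximates it in mean square at $t=\tau\eps^{-3}$.
\end{corollary}

\begin{theorem}[Radiative transfer]\label{th2}
Suppose that Condition~\ref{cond} is satisfied. Let $a(x,k)$ be a $(3\times3)$-matrix-valued function of class $C_0^\infty(\R^3\times(\R^3\setminus\{0\}))$. Let $a_\tau$ be the solution of the problem
\begin{equation}\label{RT}
\partial_\tau a_\tau=c\,n\cdot\nabla_xa_\tau-\Gamma a_\tau+\K a_\tau,\qquad a_0=P_naP_n .
\end{equation}
Let $f\in J$, $\tau\ge0$, and $H_\eps=U_\eps(\tau\eps^{-3})f$. Then
$$
\lim_{\eps\to0}\E\,\Bigl|\bigl(a(\eps^3x,D)H_\eps,H_\eps\bigr)-\int\bigl(a_\tau(0,k)\hat f(k),\hat f(k)\bigr)\,dk\Bigr|=0 .
$$
\end{theorem}

The operator $\K$ is symmetric with respect to the trace pairing, because $\P$ is selfadjoint. So the theorem says that the matrix Wigner measure of $H_\eps$ converges in probability to the solution of
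$$
\partial_\tau\mathcal W+c\,n\cdot\nabla_x\mathcal W+\Gamma\mathcal W=\K\mathcal W,\qquad
\mathcal W|_{\tau=0}=\delta(x)\,\hat f\hat f^* .
$$
The identity $\K P_n=\Gamma P_n$ expresses conservation of energy.

\section{The auxiliary operator}\label{S2}

\subsection{Definition of the operator $X$}
Fix a compact interval $\mathcal I\subset(0,\infty)$ and put $z_0=\max\mathcal I+2$. Choose a smooth function $s\ge0$ on $[0,\infty)$ with bounded support such that
$$
s=s_0\ \text{ on }[0,r_0],\qquad s_0^2>z_0,\qquad r_0^2>\Lambda z_0 .
$$
Put $S=s(|D|)$ and $s_x=S(\cdot,x)$. Since $\L_\eps\ge-\Lambda^{-1}\Delta$, the form of $\L_\eps+S^2-z$ is uniformly coercive on $H^1$ for $|z|\le z_0$. We put
$$
R=(\L_\eps+S^2-z)^{-1},\qquad X=SRS .
$$
Next, let $z=\lambda+i\zeta$, where $\lambda\in\mathcal I$ and $\eps^3\le\zeta\le1$. We put
$$
G=(\L_\eps-z)^{-1},\qquad Y=SGS,\qquad Z=I+Y .
$$
The resolvent identity shows that $Z=(I-X)^{-1}$. The kernels of $X$ and $Y$ are smooth and symmetric, e.g., $Y(x,x')=Y(x',x)^t$.

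Conjugation by $\langle\delta(\cdot-x)\rangle^N$ changes the forms of $\L_\eps$ and $S^2$ by $O(\delta)$ in the $H^1$-norm. As operators from $H^{-1}$ to $H^1$, we have $\|R\|\le C$ and $\|G\|\le C/\zeta$. Hence, for every $N$ and every configuration,
\begin{gather}
\|\langle\cdot-x\rangle^NRs_x\|_{H^1}\le C_N,\qquad |X(x,x')|\le C_N\langle x-x'\rangle^{-N},\label{decX}\\
|Y(x,x')|\le C_N\eps^{-3}\langle\eps^3(x-x')\rangle^{-N}.\label{decY}
\end{gather}
The same bounds hold for the derivatives of the kernels. Since $G^*G=\zeta^{-1}\Im G$, we also have
\begin{equation}\label{Ward}
Y^*Y\le C\zeta^{-1}\Im Y,\qquad \|Y(\cdot,x)\|_2^2\le C\zeta^{-1}|Y(x,x)| .
\end{equation}

\subsection{The local electric field}

\begin{lemma}\label{local}
Let $\eps\le r\le1$, and let $\div\eta^\eps E=0$ in $B_r$. Then
$$
\eps^{-3}\int_{B_\eps}|E|^2\le Cr_*^3\Bigl(r^{-3}\int_{B_r}|E|^2+r\,\|\rot E\|^2_{L_6(B_r)}\Bigr).
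$$
\end{lemma}

\begin{proof}
If $\eps r_*\ge r$, this is obvious. Otherwise, let $r_j=2^{-j}r$, and choose $l$ with $\eps r_*\le r_l<2\eps r_*$. In $B_{r_j}$, write $E=\nabla v_j+E_j$, where $E_j$ is orthogonal to all gradients with the weight $\eta^\eps$. Then $\div\eta^\eps\nabla v_j=0$. In a ball of radius $r_j$, the $L_2$-distance from $E$ to the gradients is at most $Cr_j\|\rot E\|_{L_2}$. Therefore, the quadratic mean of $E_j$ over $B_{r_j}$ does not exceed $Cr_j^{1/2}\|\rot E\|_{L_6(B_r)}$. On $B_{r_l}$ we have
$$
E=E_l+\nabla v_0+\sum_{j<l}\nabla(v_{j+1}-v_j),\qquad \nabla(v_{j+1}-v_j)=E_j-E_{j+1}.
$$
Apply Proposition~\ref{Lip} to each gradient and sum. It remains to pass from $B_{r_l}$ to $B_\eps$, which costs the factor $Cr_*^3$.
\end{proof}

Put $u_x=Rs_x$ and $E_x=(\eta^\eps)^{-1}\rot u_x$. These are matrix fields, and
\begin{equation}\label{curlE}
\div\eta^\eps E_x=0,\qquad \rot E_x=s_x+(z-S^2)u_x+\nabla\div u_x .
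\end{equation}
The last term equals $\nabla\div(-\Delta+S^2-z)^{-1}s_x$, which is a deterministic Schwartz function. Put $\rho(x)=\langle x\rangle^{-10}$. By \eqref{decX} and the embedding $H^1\subset L_6$, the $L_2$-norm of $E_x$ and the $L_6$-norm of $\rot E_x$ over $y+B_1$ are at most $C\rho(x-y)$. Lemma~\ref{local} gives
\begin{equation}\label{Ebound}
\eps^{-3}\int_{y+B_\eps}|E_x|^2\le Cr_*(y/\eps)^3\rho(x-y)^2 .
\end{equation}

Let $R^0$ be defined as $R$, with $\eta^\eps$ replaced by $\eta^0$. Almost surely,
\begin{equation}\label{hom}
u_x\to R^0s_x\ \text{ weakly in }H^1,\qquad E_x\to c^2\rot R^0s_x\ \text{ weakly in }L_2 .
\end{equation}
Indeed, apply the div-curl lemma to both sides of the identity $(\eta^\eps E_x)^t\Phi^\eps=E_x^t(\eta^\eps\Phi^\eps)$. It shows that weak limits $u^0$, $E^0$ satisfy $\rot u^0=\eta^0E^0$, and then \eqref{curlE} identifies them. The same is true if $z$ depends on $\eps$ and converges.

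For $z=\lambda\in\mathcal I$, the operator $\cE=c^2\rot R^0S$ is the convolution with a real Schwartz function $\cE(x)=\cE(-x)^t$. Its symbol is
$$
\widehat\cE(k)=\alpha(|k|)V_n,\qquad \alpha(r)=\frac{c^2r\,s(r)}{c^2r^2+s(r)^2-\lambda}.
$$

\subsection{The effect of one Poisson point}
Given $y\in\R^3$, we use the superscript $+$ for objects corresponding to the configuration $\Pi\cup\{y/\eps\}$. We put $D_yF=F^+-F$ and $D_yX=\eps^3W_y$.

\begin{lemma}\label{point}
With $\xi_y=Cr_*(y/\eps)^3$, we have
\begin{equation}\label{Wbound}
|W_y(x,x')|\le\xi_y\,\rho(x-y)\rho(x'-y).
\end{equation}
If $z\to\lambda\in\mathcal I$ as $\eps\to0$, then for all $x,x'$ and $p<\infty$
\begin{equation}\label{Wlim}
\bigl\|W_y(x+y,x'+y)-\cE(x)\Theta(y/\eps)\cE(-x')\bigr\|_{(p)}\to0 .
\end{equation}
The same statements hold for $W_y^*$.
\end{lemma}

\begin{proof}
By stationarity, we may take $y=0$. The resolvent identity gives
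\begin{equation}\label{Wform}
W_0(x,x')=\int_{B_1}(\eta^+-\eta)(v)\,E_x(\eps v)^tE^+_{x'}(\eps v)\,dv .
\end{equation}
The difference $u_x^+-u_x$ is divergence-free. It solves a coercive problem whose right-hand side is the curl of a field supported in $B_\eps$ and bounded by $C|E_x|$. Hence,
\begin{equation}\label{diff}
\|u_x^+-u_x\|_{H^1}+\|E_x^+-E_x\|_2\le C\|E_x\|_{L_2(B_\eps)} .
\end{equation}
Together with \eqref{Ebound}, this proves \eqref{Wbound}.

Put $\widetilde E=E_x-\Phi^\eps\cE(-x)$. By \eqref{hom} and the div-curl lemma, almost surely
$$
\eta^\eps|\widetilde E|^2\to\eta^0|\cE(\cdot-x)-\cE(-x)|^2
$$
in the sense of distributions. Apply Lemma~\ref{local} to $\widetilde E$, let $\eps\to0$, and then let $r\to0$. We obtain
$E_x(\eps\,\cdot)\to\Phi\,\cE(-x)$ strongly in $L_2(B_1)$.

By \eqref{Ebound} and \eqref{diff}, the field $\psi=(E^+_x-E_x)(\eps\,\cdot)$ is bounded in $L_2(\R^3)$. By \eqref{curlE}, $\|\rot\psi\|_2=O(\eps)$. Moreover,
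$$
\div\bigl(\eta^+\psi+(\eta^+-\eta)E_x(\eps\,\cdot)\bigr)=0 .
$$
Consequently, $\psi\to\Psi\,\cE(-x)$ weakly. Now we can pass to the limit in \eqref{Wform} almost surely, and \eqref{Wlim} follows by dominated convergence. Passing to the adjoint only replaces $z$ by $\bar z$.
\end{proof}

\subsection{The mean of $X$}
The operators $\E X$ and $\E Z$ commute with motions. Hence, they are Fourier multipliers, and on $k^\perp$ their symbols are scalar. We denote these scalars by $\sx(r,z)$ and $\sz(r,z)$, where $r=|k|$. On $J^\perp$, the operator $Y$ is the deterministic multiplier $s^2/(r^2-z)$.

By \eqref{decX}, \eqref{hom}, and analyticity in $z$,
$$
\sx\to\sx^0=\frac{s(r)^2}{c^2r^2+s(r)^2-z}
$$
together with all derivatives, locally uniformly for $|z|<z_0$. For real $z$, the function $\sx$ is real. So, if $c^2r^2$ lies in a neighborhood of $\mathcal I$, the function $1-\sx(r,\cdot)$ has a simple real zero $\lambda_\eps(r)$ near $c^2r^2$. Near the zeros,
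\begin{equation}\label{fact}
1-\sx=(\lambda_\eps(r)-z)\beta_\eps(r,z),\qquad \lambda_\eps\to c^2r^2,\quad \beta_\eps\to(c^2r^2+s_0^2-z)^{-1},
\end{equation}
with convergence in $C^1$. Define $r_\eps$ by $\lambda_\eps(r_\eps)=\lambda$. Then
\begin{equation}\label{d}
d:=|1-\sx|\asymp\min\{1,|r-r_\eps|+\zeta\},\qquad |\Im\sx|\le C\zeta .
\end{equation}

\section{A priori estimates for the resolvent}\label{S3}

\subsection{Preliminaries}
We write $F\prec a$ if $\|F\|_{(p)}\le C_{p,\delta}\,\eps^{-\delta}a$ for all $p<\infty$ and $\delta>0$, uniformly in the parameters involved.

Every random quantity below is bounded by a power of $\eps^{-1}$ times a variable with uniformly bounded moments. By \eqref{decY}, all integrands decay rapidly on the scale $\eps^{-3}$. Therefore, we may restrict integrals to balls of radius $\eps^{-4}$. We may also discard events of probability $O(\eps^\infty)$, even if they depend on the variable of integration. The resulting errors are $\prec\eps^N$ for all $N$, and we do not display them. In particular, a factor which is $\prec1$ uniformly in the variable of integration can be taken out of the integral of a nonnegative function.

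We use the covariance identity \cite[Theorem~20.2]{LP}. For square integrable functionals with square integrable differences, it reads
\begin{equation}\label{cov}
\E\,\mathring F_1F_2=\varrho\eps^{-3}\int\E\bigl[(\P D_yF_1)\,D_yF_2\bigr]\,dy .
\end{equation}
It implies the Poincar\'e inequality. For bounded $F$ and $p\ge4$, apply the latter to $|\mathring F|^{p/2}$:
$$
\E|\mathring F|^p\le\bigl(\E|\mathring F|^{p/2}\bigr)^2+C\eps^{-3}\,\E\int\bigl(|\mathring F|^{p-2}|D_yF|^2+|D_yF|^p\bigr)\,dy .
$$
Interpolating the first term between $L_2$ and $L_p$ and using Young's inequality, we get
\begin{equation}\label{mom}
\|\mathring F\|_{(p)}\le C_p\Bigl\|\eps^{-3}\!\int|D_yF|^2dy\Bigr\|_{(p/2)}^{1/2}+C_p\Bigl(\eps^{-3}\!\int\E|D_yF|^pdy\Bigr)^{1/p}.
\end{equation}

For a function or a measure $g$, put $[g]_y=\int\rho(x-y)|g(x)|\,dx$. As a function of $y$, it satisfies $\|[g]\|_\infty\le C\|[g]\|_4\le C\|g\|_4$. So \eqref{mom} and H\"older's inequality yield the following rule:
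\begin{equation}\label{rule}
\begin{gathered}
\text{if }|D_yF|\le\eps^3\xi'_y\,[g_1]_y[g_2]_y,\quad \xi'_y\prec1,\quad \|[g_j]\|_4\prec a_j,\\
\text{then }\mathring F\prec\eps^{3/2}a_1a_2 .
\end{gathered}
\end{equation}
The rule extends to finite sums of such bounds.

\subsection{Fluctuations and the mean}
In this subsection we assume that
\begin{equation}\label{weak}
Y(x,x')\prec\eps^{-1}.
\end{equation}
We have
\begin{equation}\label{DZ}
D_yY=D_yZ=\eps^3ZW_yZ^+ .
\end{equation}
Put $Z_x=Z(\cdot,x)=\delta_x+Y(\cdot,x)$ and $m_y=\int\rho(x-y)[Z_x]_y\,dx$. If $g=Z\phi$ and $g^+=Z^+\phi$, then \eqref{Wbound} and \eqref{DZ} give $[g^+-g]_y\le\eps^3\xi_ym_y[g^+]_y$. By \eqref{weak}, outside an event of probability $O(\eps^\infty)$,
\begin{equation}\label{plus}
[g^+-g]_y\le\eps\,[g]_y .
\end{equation}
In particular, $|D_yY(x,x')|\le2\eps^3\xi_y[Z_x]_y[Z_{x'}]_y$. By \eqref{rule}, for $a\ge1$,
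\begin{equation}\label{fluct}
\|Y(\cdot,x)\|_4\prec a\quad\Longrightarrow\quad \mathring Y(x,x')\prec\eps^{3/2}a^2 .
\end{equation}

Let $e_k(x)=e^{ik\cdot x}p$, where $p\perp k$ and $|p|=1$. The field $e^{-ik\cdot x}Ze_k$ is stationary. We put
$$
\nu(|k|)=1+\|(Ze_k)(0)\|_{(2)},\qquad m=1+\sup_{x,x'}\|Y(x,x')\|_{(4)} .
$$
Take the expectation of $(I-X)Z=I$ and use \eqref{cov} and \eqref{DZ}. This gives the basic equation
\begin{equation}\label{Dyson}
(1-\sx)\sz\,p-p=\varrho\eps^3\int\E\bigl[(\P W_y)ZW_yZ^+e_k\bigr](0)\,dy .
\end{equation}

\begin{lemma}\label{mean}
Suppose that \eqref{weak} holds and $\eps^3m\le\zeta$. Then
\begin{gather}
\nu\le C/d,\qquad |\sz-(1-\sx)^{-1}|\le C\eps^3m/d^2,\label{crude}\\
|\E Y(x,x')|\le C_1,\qquad \E Y(x,x')\prec\langle x-x'\rangle^{-1}.\label{EY}
\end{gather}
The constants do not depend on $m$.
\end{lemma}

\begin{proof}
By \eqref{Wbound}, \eqref{plus}, and H\"older's inequality, the right-hand side of \eqref{Dyson} is at most $C\eps^3m\nu$. So $|\sz-(1-\sx)^{-1}|\le C\eps^3m\nu/d$. The symbol of $\E Y^*Y$ on $k^\perp$ is $\E|(Ye_k)(0)|^2$. Hence, by \eqref{Ward} and \eqref{d},
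$$
\nu^2\le C+C\zeta^{-1}\Im\sz\le Cd^{-2}+C\eps^3m\zeta^{-1}\nu d^{-1}.
$$
This proves \eqref{crude}.

The part of $\E Y(x,0)$ corresponding to $J$ equals
$$
\frac1{2\pi^2}\int(\sz(r)-1)\,j(r,x)\,r^2dr,\qquad j(r,x)=\int P_ne^{irn\cdot x}dn .
$$
The integral is taken over $\operatorname{supp}s$. We have $|j|\le C\langle rx\rangle^{-1}$ and $|\partial_rj|\le C/r$. Since $|\sz|\le C/d$, the integral is $O(\langle x\rangle^{-1}|\log\eps|)$. Replacing $\sz$ by $(1-\sx)^{-1}$ changes it by at most $C\eps^3m/\zeta\le C$. After that, by \eqref{fact}, the singular part is a Cauchy integral with a uniformly Lipschitz density, so it is bounded. The explicit part corresponding to $J^\perp$ is estimated in the same way.
\end{proof}

\subsection{Induction on the imaginary part}

\begin{proposition}\label{apriori}
{\rm1)} For $\eps^3\le\zeta\le1$ and any ball $B$ of radius $\eps^{-4}$,
\begin{gather}
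\bigl\|\1_BS|G|^{1/2}\bigr\|_{L_2\to L_4}\prec\eps^{-3/8},\qquad \|Y(\cdot,x)\|_4\prec\eps^{-3/8},\label{L4}\\
Y(x,x')\prec1,\qquad \mathring Y(x,x')\prec\eps^{3/4}.\label{conc}
\end{gather}
{\rm2)} There is $\sigma_0\ge1$ such that for $\sigma_0\eps^3\le\zeta\le1$ we have $m\le C$, and \eqref{crude}, \eqref{EY} hold.
\end{proposition}

\begin{proof}
By the spectral theorem,
\begin{equation}\label{mono}
|G|\le C+C\sum_{\substack{j\ge0\\2^j\zeta\le1}}\Im G(\lambda+i2^j\zeta),\qquad
\Im G(\lambda+i\zeta)\le\frac{\zeta'}\zeta\Im G(\lambda+i\zeta')\quad(\zeta\le\zeta').
\end{equation}
Moreover, $|Y(x,x')|\le C\||G|^{1/2}s_x\|_2\,\||G|^{1/2}s_{x'}\|_2$.

\emph{Step 1.} Fix $\delta\in(0,1)$. We claim that
\begin{equation}\label{step1}
\E Y(x,x')\prec\langle x-x'\rangle^{-1},\qquad \mathring Y(x,x')\prec\eps^{3/2}\qquad\text{for }\eps^{3-\delta}\le\zeta\le1 .
\end{equation}
Suppose that $Y(x,x)\prec1$ for $\zeta_0\le\zeta\le1$. This is true for $\zeta_0=1$. Let $\zeta\ge\max\{\eps^{\delta/2}\zeta_0,\eps^{3-\delta}\}$. By \eqref{mono}, $Y(x,x')\prec\eps^{-\delta/2}$. So Lemma~\ref{mean} applies and gives the first relation in \eqref{step1}.

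Suppose that $\mathring Y(x,x')\prec a$; this is true for $a=\eps^{-\delta/2}$. We have $|Y|^4\le C|\E Y|^4+C|\mathring Y|^2|Y|^2$ for the kernels, and $\langle x\rangle^{-4}$ is integrable. So \eqref{Ward} gives
$$
\|Y(\cdot,x)\|_4^4\prec1+a^2\eps^{-\delta/2}\zeta^{-1}.
$$
By \eqref{fluct}, $\mathring Y(x,x')\prec\eps^{3/2}+\eps^{\delta/4}a$. Finitely many repetitions yield the second relation in \eqref{step1}. In particular, $Y(x,x)\prec1$ in the enlarged range of $\zeta$. Finitely many enlargements prove the claim.

\emph{Step 2.} Let $\zeta\ge\eps^{3-\delta}$ and $K=\1_B(\Im Y)\1_B$. Both $\E K$ and $\mathring K$ have norm at most $C\eps^{-3}$ in $L_2$. By \eqref{step1} and the Hardy--Littlewood--Sobolev inequality, $\|\E K\|_{L_{6/5}\to L_6}\prec1$. By \eqref{step1} and a union bound over a fine net in $B\times B$, we have $\|\mathring K\|_{L_1\to L_\infty}\prec\eps^{3/2}$. Interpolating in each case, we obtain
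$$
\|K\|_{L_{4/3}\to L_4}\prec\eps^{-3/4}.
$$

Now let $\zeta\ge\eps^3$. The inequalities \eqref{mono} reduce estimates for $S|G|S$ to the range just considered, with the loss of a factor $C\eps^{-\delta}|\log\eps|$. Since $\delta$ is arbitrary,
$$
\|\1_BS|G|S\1_B\|_{L_{4/3}\to L_4}\prec\eps^{-3/4},\qquad \||G|^{1/2}s_x\|_2\prec1 .
$$
This gives \eqref{L4} and $Y(x,x')\prec1$. The second relation in \eqref{conc} follows from \eqref{fluct}.

\emph{Step 3.} By \eqref{conc} and \eqref{EY}, we have $m\le C_1+2$ whenever $\eps^3m\le\zeta$. The last inequality holds for $\zeta=1$, and $m$ is continuous in $\zeta$. Hence, it holds for all $\zeta\in[\sigma_0\eps^3,1]$, where $\sigma_0=C_1+3$.
\end{proof}

\section{The mean resolvent. Proof of Theorem \ref{th1}}\label{S4}

From now on, $z$ depends on $\eps$ and tends to an interior point $\omega^2$ of $\mathcal I$, where $\omega>0$. We assume that $\sigma_0\eps^3\le\zeta\le C\eps^3$. The objects $\cE$ and $\alpha$ correspond to the point $\omega^2$.

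\subsection{An averaging lemma}

\begin{lemma}\label{aver}
Let $K=K_1$ or $K=I+K_1$, where $K_1$ is a random kernel such that
$$
\sup_{x,x'}\|K_1(x,x')\|_{(4)}\le C,\qquad \sup_{x,x'}\|\mathring K_1(x,x')\|_{(4)}\to0 .
$$
Suppose that $(\cE\,(\E K)\,\cE)(y,y)=e^{i\eps^3\kappa\cdot y}M$, where $\kappa$ is fixed and $M$ may depend on $\eps$. Then
$$
\varrho\int\E\bigl[(\P W_y)KW_yh\bigr](0)\,dy=\bigl(\cE\,\Q[M]\,\cE\,\E h\bigr)(0)+o(1),
$$
uniformly over all random fields $h$ with $\sup_x\|h(x)\|_{(2)}\le1$. Either factor $W_y$ may be replaced by $W_y^*$.
\end{lemma}

\begin{proof}
Use H\"older's inequality with the exponents $8,4,8,2$, Lemma~\ref{point}, and dominated convergence. With an error $o(1)$, we may replace $K$ by $\E K$, and $W_y(x,x')$ by $\cE(x-y)\Theta(y/\eps)\cE(y-x')$. We may also replace the phase $e^{i\eps^3\kappa\cdot y}$ by $1$. We arrive at $\E\int\Xi(x')h(x')\,dx'$, where
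$$
\Xi(x')=\varrho\int\cE(-y)\,(\P\Theta)(y/\eps)\,M\,\Theta(y/\eps)\,\cE(y-x')\,dy .
$$
The matrices $M$ are bounded. By the mean ergodic theorem, $\|\mathring\Xi(x')\|_{(2)}\to0$. Also, $\|\Xi(x')\|_{(2)}\le C\rho(x')$. So we may replace $\Xi$ by its mean.
\end{proof}

\subsection{The mean resolvent near the spectrum}
Below, $\Gamma$ stands for its value at $|k|=\omega/c$.

\begin{proposition}\label{one}
There is a real number $\vartheta$, depending on $\omega$ and bounded for $\omega^2\in\mathcal I$, with the following property. If $\lambda_\eps(r)-z=O(\eps^3)$, then
\begin{equation}\label{Lor}
\eps^3\sz(r,z)=\frac{s_0^2}{\eps^{-3}(\lambda_\eps(r)-z)-2\omega(\vartheta+i\Gamma/2)}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
We have $(\cE(\E Z)\cE)(y,y)=g_\eps\1$, where
$$
g_\eps=\frac1{3\pi^2}\int\alpha^2\sz\,r^2dr .
$$
By \eqref{EY}, the numbers $g_\eps$ are bounded, and $\Im g_\eps\ge0$. In \eqref{Dyson}, replace $Z^+$ by $Z$ with the help of \eqref{plus}. Then apply Lemma~\ref{aver} with $K=Z$ and $h=Ze_k/\nu$. Its hypotheses hold by Proposition~\ref{apriori}. Since $\nu\le C\eps^{-3}$, we obtain
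\begin{equation}\label{sce}
(1-\sx-\eps^3qg_\eps\alpha^2)\,\sz=1+o(1).
\end{equation}
If $\lambda_\eps(r)-z=O(\eps^3)$, then $\alpha(r)\to c\omega/s_0$. By \eqref{fact},
\begin{equation}\label{Lor0}
\eps^3\sz=\frac{s_0^2}{\eps^{-3}(\lambda_\eps(r)-z)-qc^2\omega^2g_\eps}+o(1).
\end{equation}
The imaginary part of the denominator is at most $-\sigma_0$.

It remains to find the limit of $g_\eps$. First, we claim that
$$
\int\alpha^2\bigl(\sz-(1-\sx)^{-1}\bigr)r^2dr\to0 .
$$
Substitute $r=r_\eps+\eps^3v$. By \eqref{crude}, the new integrand is bounded by $C\langle v\rangle^{-2}$. Pass to a subsequence along which $g_\eps$ and $\eps^{-3}\zeta$ converge. By \eqref{Lor0}, the integrand tends to a multiple of $(v-v_1)^{-1}-(v-v_2)^{-1}$ with $\Im v_1,\Im v_2>0$. The integral of this function over $\R$ is zero, which proves the claim.

By \eqref{fact} and the Plemelj formula, it follows that
$$
g_\eps\to g=\frac1{3\pi^2}\int\frac{\alpha^2r^2\,dr}{1-\sx^0(r,\omega^2+i0)},\qquad
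\Im g=\frac1{3\pi^2}\cdot\frac{c^2\omega^2}{s_0^2}\cdot\frac{\omega^2}{c^2}\cdot\frac{\pi s_0^2}{2c\omega}=\frac{\omega^3}{6\pi c}.
$$
Thus, $qc^2\omega^2\Im g=\omega\Gamma$. We put $\vartheta=\frac12qc^2\omega\Re g$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
By the invariance under motions, there are measures $\mu_r^\eps$ on $[0,\infty)$ such that, on $J$, the operator $\E\,\phi(\L_\eps)$ is the multiplier $\int\phi\,d\mu^\eps_{|k|}$ for every bounded Borel function $\phi$. We have
$$
\sz(r,z)-1=s(r)^2\int\frac{d\mu_r^\eps(\lambda)}{\lambda-z}.
$$
For each nonreal $z$, the left-hand side is continuous in $r$, because the kernel of $\E Y$ is integrable. As $r_0$ is arbitrary, we may take $\mu_r^\eps$ to be defined for every $r>0$, vaguely continuous in $r$, and of mass at most $1$.

Fix $r>0$, put $\omega=cr$, and choose $\mathcal I$ containing $\omega^2$ in its interior. Apply \eqref{Lor} with $z=\lambda_\eps(r)+\eps^3w$, $\Im w>\sigma_0$. Let $\tilde\mu^\eps$ be the image of $\mu^\eps_r$ under the map $\lambda\mapsto\eps^{-3}(\lambda-\lambda_\eps(r))$. We see that its Stieltjes transform converges to
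$$
\bigl(-w-2\omega\vartheta-i\omega\Gamma\bigr)^{-1}
$$
on an open set. By Vitali's theorem, it converges in the whole upper half-plane. Therefore, $\tilde\mu^\eps$ converges weakly to the Cauchy distribution with center $-2\omega\vartheta$ and half-width $\omega\Gamma$ (a point mass if $q=0$).

Hence, the distribution of $\eps^{-3}(\lambda^{1/2}-\lambda_\eps(r)^{1/2})$ tends to the Cauchy distribution with center $-\vartheta$ and half-width $\Gamma/2$. Characteristic functions then converge locally uniformly. So the symbol $\mathsf u_\eps(r,t)$ of $\E\,U_\eps(t)$ satisfies
\begin{equation}\label{symb}
\mathsf u_\eps(r,\tau\eps^{-3})=e^{-i\tau\eps^{-3}\lambda_\eps(r)^{1/2}}\bigl(e^{i\tau\vartheta-\tau\Gamma/2}+o(1)\bigr),
\end{equation}
uniformly for bounded $\tau\ge0$.

Take $r=1$ and put $\Omega(\eps)=\eps\bigl(\lambda_\eps(1)^{1/2}-\eps^3\vartheta\bigr)$ for small $\eps$. For other values of the argument, put $\Omega(r)=cr$. By scaling,
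$$
\mathsf u_\eps(r,t)=\mathsf u_{\eps r}(1,rt),\qquad r\tau\eps^{-3}=\tau r^4(\eps r)^{-3}.
$$
Therefore, the difference of the two symbols in Theorem~\ref{th1} tends to zero uniformly for bounded $r$ and $\tau$. It is bounded by $2$ for all $r$. This implies convergence in the norm of operators from $J\cap H^1$ to $L_2$. \qed

\section{The product of two resolvents. Proof of Theorem \ref{th2}}\label{S5}

\subsection{Reduction}
Write $a(x,k)$ as a Fourier integral in $x$ and approximate $f$ in $J$. By dominated convergence, it suffices to treat the case where
$$
a(x,k)=e^{i\kappa\cdot x}b(k),\qquad b=P_nbP_n,\qquad b,\ \hat f\in C_0^\infty(\R^3\setminus\{0\}).
$$
In this case, $a_\tau=e^{i\kappa\cdot x}b_\tau$, where
\begin{equation}\label{btau}
\partial_\tau b_\tau=(ic\,\kappa\cdot n-\Gamma+\K)b_\tau,\qquad b_0=b .
\end{equation}
Let $P$ be the projection onto $J$, and let $A=Pe^{i\eps^3\kappa\cdot x}b(D)P$. We must prove that
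$$
F_\eps(\tau):=\bigl(AU_\eps(\tau\eps^{-3})f,U_\eps(\tau\eps^{-3})f\bigr)\to F(\tau):=\int(b_\tau\hat f,\hat f)\,dk
$$
in the norm $\|\cdot\|_{(1)}$.

Choose $\mathcal I$ so that its interior contains $c^2|k|^2$ for all $k$ in the supports of $b$ and $\hat f$. Then $Sf=s_0f$ and $SA=AS=s_0A$. Let
$$
w=\omega+i\sigma\eps^3,\qquad z=w^2,
$$
where $\omega^2$ is an interior point of $\mathcal I$ and $\sigma\ge\sigma_1$ is fixed. The number $\sigma_1$ is so large that $\zeta\ge\sigma_0\eps^3$ and $2\sigma_1>\|\K\|$ on the frequencies involved. Then the Laplace transform $\sa=\int_0^\infty e^{-2\sigma\tau}b_\tau\,d\tau$ is the unique solution of
\begin{equation}\label{lap}
(2\sigma+\Gamma-ic\,\kappa\cdot n)\,\sa=b+\K\sa
\end{equation}
on each of the spheres $|k|=\omega/c$.

\subsection{The operator $T$}
We put $T=Z^*AZ$. By \eqref{DZ},
\begin{equation}\label{DT}
D_yT=\eps^3(Z^+)^*W_y^*T+\eps^3TW_yZ^++\eps^6(Z^+)^*W_y^*TW_yZ^+ .
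\end{equation}

\begin{lemma}\label{Tconc}
For every $p$, we have $\|\eps^3T(x,x')\|_{(p)}\le C_p$. Moreover, $\eps^3\mathring T(x,x')\prec\eps^{3/4}$.
\end{lemma}

\begin{proof}
By \eqref{EY} and \eqref{conc}, all moments of $Y(x,x)$ are bounded. The symbol of $A$ has compact support. So the first statement follows from \eqref{Ward}.

The function $AZ_x$ has bounded spectrum, and its $L_2$-norm is $\prec\eps^{-3/2}$. By \eqref{L4} and the bound $\||G|^{1/2}\|\le\eps^{-3/2}$,
$$
\|T(\cdot,x)\|_4=\|(I+Y^*)AZ_x\|_4\prec\eps^{-3/8-3}.
$$
The same is true for $T^*$. By \eqref{DT}, \eqref{plus}, and the first statement,
$$
|D_yT(x,x')|\le\eps^3\xi'_y\Bigl([Z_x]_y[T(\cdot,x')]_y+[T^*(\cdot,x)]_y[Z_{x'}]_y+[Z_x]_y[Z_{x'}]_y\Bigr),
$$
where $\xi'_y\prec1$. Now \eqref{rule} and \eqref{L4} give $\mathring T(x,x')\prec\eps^{3/2-3/8-27/8}=\eps^{-9/4}$.
\end{proof}

Translations multiply $A$ by a phase. Hence, $\E T=e^{i\eps^3\kappa\cdot x}\widehat T(D)$. Put $k'=k+\eps^3\kappa$. The matrix $\widehat T(k)$ maps $k^\perp$ to $(k')^\perp$, annihilates $k$, and vanishes for $|k|\notin\operatorname{supp}s$. By stationarity, the Cauchy--Schwarz inequality, and \eqref{crude},
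\begin{equation}\label{That}
|\widehat T(k)|\le C\nu(|k|)\nu(|k'|)\le Cd^{-2}.
\end{equation}
Also, $\|(Te_k)(x)\|_{(2)}\le C\eps^{-6}$, since $\|T\|\le C\eps^{-6}$ for every configuration.

\begin{proposition}\label{two}
In the sense of weak convergence of measures,
$$
\frac{4\omega^2}{s_0^4}\,\eps^3\widehat T(k)\,dk\to2\pi\,\sa(k)\,\delta(c|k|-\omega)\,dk .
$$
\end{proposition}

\begin{proof}
Take the expectation of $(I-X^*)T=AZ$ and use \eqref{cov}:
$$
(I-\E X^*)\,\E T=A\,\E Z+\varrho\int\E\bigl[(\P W_y^*)D_yT\bigr]\,dy .
$$
Apply this identity to $e_k$ and evaluate at $0$. We substitute \eqref{DT} and replace $Z^+$ by $Z$ with the help of \eqref{plus}.

For the first term of \eqref{DT}, we use Lemma~\ref{aver} with $K=Z^*$ and $h=\eps^6Te_k$. For the second, we use it with $K=\eps^3T$ and $h=\eps^3Ze_k$; its hypotheses hold by Lemma~\ref{Tconc}. The third term contributes $O(1)$. On $k^\perp$, we obtain
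$$
\overline{\bigl(1-\sx-\eps^3qg_\eps\alpha^2\bigr)(|k'|)}\ \widehat T(k)
=\bigl(b(k)+\alpha^2V_n\Q[M_\eps]V_n\bigr)\sz(|k|)+o(\eps^{-3}),
$$
where
$$
M_\eps=\frac{\eps^3}{(2\pi)^3}\int\widehat\cE(k')\,\widehat T(k)\,\widehat\cE(k)\,dk .
$$
By \eqref{That}, the matrices $M_\eps$ are bounded. Pass to a subsequence along which $M_\eps\to M$.

Put $k=(r_\eps+\eps^3v)n$. For fixed $v$ and $n$, relations \eqref{sce} and \eqref{Lor} show that
$$
\frac{4\omega^2}{s_0^4}\,\eps^6\widehat T(k)\to
\frac{b+\alpha^2V_n\Q[M]V_n}{\bigl(cv+c\,\kappa\cdot n-\vartheta+i\gamma\bigr)\bigl(cv-\vartheta-i\gamma\bigr)},
\qquad \gamma=\sigma+\Gamma/2 .
$$
On the right, $b$ and $\alpha$ are taken at $|k|=\omega/c$. By \eqref{That}, the left-hand side is bounded by $C\langle v\rangle^{-2}$. Integrating over $v$, we get the required convergence, with $\sa$ replaced by
$$
\tilde\sa=\frac{b+\alpha^2V_n\Q[M]V_n}{2\sigma+\Gamma-ic\,\kappa\cdot n}.
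$$
Substitute this in the definition of $M_\eps$ and recall that $\alpha=c\omega/s_0$. We find
$$
\alpha^2M=\frac{\alpha^4s_0^4}{4\omega^2}\cdot\frac1{(2\pi)^3}\cdot\frac{2\pi}c\cdot\frac{4\pi\omega^2}{c^2}\int V_n\tilde\sa V_n\,dn
=\frac{c\,\omega^4}{4\pi}\int V_n\tilde\sa V_n\,dn .
$$
By \eqref{GK}, this means that $\tilde\sa$ solves \eqref{lap}. So $\tilde\sa=\sa$ for every subsequence.
\end{proof}

\subsection{Convergence of the Laplace transforms}
Put $\mathcal G=(\L_\eps^{1/2}-w)^{-1}$. By Plancherel's theorem,
\begin{equation}\label{Pl}
\int_0^\infty e^{-2\sigma\tau}F_\eps(\tau)\,d\tau=\frac{\eps^3}{2\pi}\int_\R(A\mathcal Gf,\mathcal Gf)\,d\omega .
\end{equation}
The measures $\mu_r^\eps$ concentrate at $c^2r^2$. Hence, the mean spectral measure of $f$ for $\L_\eps^{1/2}$ concentrates on a compact subset of the interior of $\mathcal I^{1/2}$. It follows that the contribution of $\omega\notin\mathcal I^{1/2}$ to \eqref{Pl} tends to zero in $\|\cdot\|_{(1)}$.

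For $\omega\in\mathcal I^{1/2}$, we use the identities
$$
\mathcal G=2wG+(\L_\eps^{1/2}+w)^{-1},\qquad (AGf,Gf)=s_0^{-4}(AYf,Yf).
$$
By \eqref{EY}, $\E\|Gf\|_2^2=\zeta^{-1}s_0^{-2}\Im(\E Yf,f)\le C\eps^{-3}$. (We enlarge $\mathcal I$ slightly in Sections~\ref{S2} and~\ref{S3}, so that these bounds are uniform up to the endpoints.) Consequently,
$$
\eps^3(A\mathcal Gf,\mathcal Gf)=4\omega^2s_0^{-4}\eps^3(Tf,f)+O(\eps^{3/2})
$$
in $\|\cdot\|_{(1)}$, and both sides are bounded in this norm uniformly in $\omega$. Since $f\in L_1$, Lemma~\ref{Tconc} allows us to replace $T$ by $\E T$. Proposition~\ref{two} and dominated convergence now show that \eqref{Pl} tends to
$$
\int(\sa\hat f,\hat f)\,dk=\int_0^\infty e^{-2\sigma\tau}F(\tau)\,d\tau .
$$
This holds for all $\sigma\ge\sigma_1$. The functions $F_\eps$ are uniformly bounded, and polynomials in $e^{-\tau}$ are dense in $C[0,\infty]$. Therefore,
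\begin{equation}\label{weakt}
\Bigl\|\int\phi\,(F_\eps-F)\,d\tau\Bigr\|_{(1)}\to0
\end{equation}
for every continuous function $\phi$ on $[0,\infty)$ with bounded support.

\subsection{Completion of the proof of Theorem \ref{th2}}
It remains to prove equicontinuity in $\tau$. Let $\mathcal T$ be a bounded random operator which is stationary up to a deterministic phase. Denote by $\mathsf N(\mathcal T)^2$ the mean square of the Hilbert--Schmidt norm of $\mathcal T\1_{[0,1]^3}$. Summing over unit cubes, we see that $\mathsf N(\mathcal T)=\mathsf N(\mathcal T^*)$. So $\mathsf N$ does not change under multiplication by $U_\eps(t)$ on either side. Moreover, $\mathsf N(\mathcal T)^2$ is the integral of the trace of the symbol of $\E\,\mathcal T^*\mathcal T$, divided by $(2\pi)^3$. Thus,
$$
\E\|\mathcal Tf\|_2^2\le C\|\hat f\|_\infty^2\,\mathsf N(\mathcal T)^2 .
$$
Put $U=U_\eps(h\eps^{-3})$, where $0\le h\le1$. It follows that
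$$
\|F_\eps(\tau+h)-F_\eps(\tau)\|_{(2)}\le C\,\mathsf N(AU-UA).
$$

Let $U^0$ be a scalar unitary multiplier which equals $\exp(-ih\eps^{-3}\lambda_\eps(|k|)^{1/2})$ near $\operatorname{supp}b$. Put $U'=U-U^0$. On $J$, the operators $\E\,U'^*U'$ and $\E\,U'U'^*$ have the symbol $2-2\Re(\overline{U^0}\,\mathsf u_\eps)$. By \eqref{symb} and dominated convergence,
$$
\mathsf N(U'A)^2+\mathsf N(AU')^2\le Ch+o(1),
$$
uniformly in $h$. Since $\lambda_\eps$ is bounded in $C^1$, we also have $\mathsf N(AU^0-U^0A)\le Ch$. Hence,
$$
\sup_{\tau\ge0}\|F_\eps(\tau+h)-F_\eps(\tau)\|_{(2)}\le Ch^{1/2}+o(1).
$$
In \eqref{weakt}, take $\phi\ge0$ with integral $1$ and support in $[\tau,\tau+h]$. Let $\eps\to0$ and then $h\to0$. Since $F$ is continuous, we obtain $\|F_\eps(\tau)-F(\tau)\|_{(1)}\to0$. \qed

\begin{thebibliography}{ZhKO}

\bibitem[AKM]{AKM} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.

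\bibitem[AS]{AS} S.~Armstrong, C.~Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[BK]{BK} F.~Benaych-Georges, A.~Knowles, \emph{Lectures on the local semicircle law for Wigner matrices}, arXiv:1601.04055.

\bibitem[BG]{BG} A.~Benoit, A.~Gloria, \emph{Long-time homogenization and asymptotic ballistic transport of classical waves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

\bibitem[BSu]{BSu} M.~Sh.~Birman, T.~A.~Suslina, \emph{Second order periodic differential operators. Threshold properties and homogenization}, St.~Petersburg Math. J. \textbf{15} (2004).

\bibitem[BDH]{BDH} A.~Black, R.~Drogin, F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint, 2025.

\bibitem[Bu]{Bu} M.~Butz, \emph{Kinetic limit for wave propagation in a continuous, weakly random medium}, thesis, Technische Universit\"at M\"unchen, 2015.

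\bibitem[Ch]{Ch} S.~Chandrasekhar, \emph{Radiative transfer}, Clarendon Press, 1950.

\bibitem[DGJ]{DGJ} T.~Dang, Y.~Gorb, S.~Jim\'enez Bola\~nos, \emph{A point-free theory of quantitative homogenization}, arXiv:2608.05077.

\bibitem[DSu]{DSu} M.~Dorodnyi, T.~Suslina, \emph{Homogenization of nonstationary periodic Maxwell system in the case of constant permeability}, arXiv:2008.03047.

\bibitem[DGO]{DGO} M.~Duerinckx, A.~Gloria, F.~Otto, \emph{The structure of fluctuations in stochastic homogenization}, Comm. Math. Phys. \textbf{377} (2020).

\bibitem[DGR]{DGR} M.~Duerinckx, A.~Gloria, M.~Ruf, \emph{A spectral ansatz for the long-time homogenization of the wave equation}, preprint, 2023.

\bibitem[EY]{EY} L.~Erd\H os, H.-T.~Yau, \emph{Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl. Math. \textbf{53} (2000).

\bibitem[GM]{GM} Y.~Gu, J.-C.~Mourrat, \emph{Scaling limit of fluctuations in stochastic homogenization}, Multiscale Model. Simul. \textbf{14} (2016).

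\bibitem[LP]{LP} G.~Last, M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.

\bibitem[LS]{LS} J.~Lukkarinen, H.~Spohn, \emph{Kinetic limit for wave propagation in a random medium}, Arch. Ration. Mech. Anal. \textbf{183} (2007).

\bibitem[Ra]{Ra} Lord Rayleigh, \emph{On the transmission of light through an atmosphere containing small particles in suspension, and on the origin of the blue of the sky}, Philos. Mag. \textbf{47} (1899).

\bibitem[RPK]{RPK} L.~Ryzhik, G.~Papanicolaou, J.~B.~Keller, \emph{Transport equations for elastic and other waves in random media}, Wave Motion \textbf{24} (1996).

\bibitem[Sp]{Sp} H.~Spohn, \emph{Derivation of the transport equation for electrons moving through random impurities}, J. Stat. Phys. \textbf{17} (1977).

\bibitem[Su1]{Su1} T.~A.~Suslina, \emph{Homogenization of a stationary periodic Maxwell system in a bounded domain in the case of constant magnetic permeability}, arXiv:1810.11328.

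\bibitem[Su2]{Su2} T.~A.~Suslina, \emph{Homogenization of the stationary Maxwell system with periodic coefficients in a bounded domain}, arXiv:1810.12294.

\bibitem[ZhKO]{ZhKO} V.~V.~Zhikov, S.~M.~Kozlov, O.~A.~Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.

\end{thebibliography}

\end{document}
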